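# Concave ends in complete Kähler manifolds can be filled

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brumberg and Leiterer proved that the concave end of a two-dimensional corona $X$ can be compactified if $H^1(X,\mathcal O)$ is Hausdorff. We prove that it suffices that, near a single level set, $H^1$ of an arbitrary nonzero holomorphic vector bundle is Hausdorff, or that meromorphic functions generically separate points, or that $X$ embeds in some complete Kähler manifold. It follows that every compact strictly pseudoconvex CR 3-manifold in $\mathbb P^n$ embeds in affine space and bounds a holomorphic chain. This answers a question of Dolbeault and Henkin.

## 1. Introduction

A *corona* is a complex surface $X$, not necessarily connected, with a smooth, proper, surjective, strictly plurisubharmonic (psh) function $\rho:X\to(a,b)$, where $-\infty\le a<b\le\infty$. A *band* is a subset $\{s<\rho<t\}$ with $a\le s<t\le b$. It is again a corona.

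A *filling* of $X$, or compactification of its concave end, is a complex space $\widehat X$ containing $X$ as an open subset such that, with $K=\widehat X\setminus X$, each set $K\cup\{\rho\le c\}$, $a<c<b$, is a compact neighbourhood of $K$. A compact CR manifold is *embeddable* if it has a smooth CR embedding in some $\mathbb C^N$.

### Known results

In dimension at least three, fillings always exist. In dimension two they need not [Ro, AS]. The main criteria known in dimension two are the following.

- A filling exists if $X$ embeds in $\mathbb C^N$ (Rossi [Ro], Harvey–Lawson [HL]). Embeddability of one regular level set implies that of the others (Epstein–Henkin [EH]).
- A filling exists if $a=-\infty$ (Marinescu–Dinh [MD]).
- A filling exists if and only if $H^1(X,\mathcal O)$ is Hausdorff (Brumberg–Leiterer [BL]). This is the counterpart of the closed range criterion for $\bar\partial_b$ [Ko].
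- A compact strictly pseudoconvex boundary is embeddable if the interior has a complete Hermitian metric whose $\bar\partial$-Laplacian is Fredholm on $(0,1)$-forms (Marinescu–Yeganefar [MY]).
- Let $M$ be a compact connected strictly pseudoconvex CR submanifold of a disc-convex (for example compact) Kähler manifold $Y$. Sarkis [Sa] proved that three conditions are equivalent: $M$ is embeddable; $M$ bounds a holomorphic chain in $Y$; $M$ has a nonconstant CR function.

Dolbeault and Henkin [DH] asked whether these last conditions always hold when $Y=\mathbb P^n$; see the formulation in [Sa, §1] and the remark in [MD, §3]. To our knowledge this question has remained open.

### New results

Call a holomorphic immersion *simple* if distinct points have distinct image germs. An immersion that is injective on a dense open set is simple. We say that meromorphic functions *separate* $x$ and $y$ if one of them is holomorphic at both points and takes different values there.

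**Theorem A.** *For a corona $X$ the following are equivalent.*

1. *$X$ has a filling.*
2. *For some band $B$ and some holomorphic vector bundle $E\to B$ of positive rank, $H^1(B,E)$ is Hausdorff.*
3. *For some band $B$, the meromorphic functions on $B$ separate the points of a dense open subset of $B$.*
4. *Some band has a simple holomorphic immersion into a complete Kähler manifold, of any dimension.*

*If they hold, the filling can be chosen to be a normal Stein surface.*

The implication (1)⇒(2), with $E=\mathcal O$, is the Andreotti–Vesentini separation theorem; see [BL, §1]. What is new is that each of (2), (3), (4) implies (1).

The theorem of [BL] is the case $B=X$, $E=\mathcal O$ of (2)⇒(1). The theorem of [MD] is a case of (4)⇒(1): if $a=-\infty$, then $-i\partial\bar\partial\log(c-\rho)$ is a complete Kähler metric on $\{\rho<c\}$. In (4) the immersion need not be proper, and there is no curvature, volume or spectral hypothesis.

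**Corollary B.** *Let $M$ be a smooth compact connected strictly pseudoconvex CR 3-manifold, CR embedded in a complete Kähler manifold $Y$. Then $M$ is embeddable. If $Y$ is compact, for instance $Y=\mathbb P^n$, then $M$ bounds a holomorphic 2-chain in $Y$.*

In higher dimensions embeddability is automatic by Boutet de Monvel's theorem, so this settles the question of Dolbeault and Henkin.

**Corollary C.** *Let $\Gamma$ be a torsion-free discrete group of automorphisms of the ball $\mathbb B^2\subset\mathbb C^2$, with limit set $\Lambda$. Every compact component of $(\partial\mathbb B^2\setminus\Lambda)/\Gamma$ is embeddable.*

This was proved in [MY] under a finite volume hypothesis, and the general case was left as a question there.

None of the words "complete", "Kähler" and "simple" can be dropped from (4). Every corona has a Kähler metric and a complete Hermitian metric. The non-fillable example of [Ro, AS] is an unramified double cover of a corona in an affine quadric, so it immerses in $\mathbb C^3$.

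### Method

The main implication is (4)⇒(1). We continue the band analytically, as far as possible, as an immersed surface. We show that this maximal continuation carries a Kähler metric that is complete in an approximate sense (§3). We then construct holomorphic functions from an $L^2$ estimate that needs no spectral gap at infinity (§4). Sections 5 and 6 prove (3)⇒(4) and (2)⇒(3).

Several ingredients are borrowed. The patching of boundary distances is modelled on the theory of locally pseudoconvex domains in Kähler manifolds (cf. [El]). Negative weights on $(0,1)$-forms are used in [MD], following Berndtsson and Siu. Our treatment of the convex boundary follows [MY], and our use of peak functions follows [BL].

## 2. Preliminaries

The results of this section are essentially known.

Let $\rho$ be a smooth function on a complex surface, strictly psh near a compact set $L$. By Taylor's formula there is $c_0>0$ with the following property. For all small $d>0$, each $x\in L$ is the centre of a coordinate ball $\{|z|<2d\}$ on which the holomorphic Levi polynomial $P_x$ satisfies

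$$P_x(x)=0,\qquad \operatorname{Re}P_x\le\rho-\rho(x)-c_0|z|^2. \tag{2.1}$$

In particular, the restriction of $\rho$ to $\{P_x=0\}$ has a strict minimum at $x$. Let $\chi_x$ be a cutoff supported in the ball and equal to $1$ on $\{|z|\le d\}$. Put $\varepsilon=c_0d^2/2$. For every holomorphic $q$ on the ball, as $\nu\to\infty$,

$$\bar\partial(\chi_xe^{\nu P_x}q)\to0\quad\text{uniformly with all derivatives on }\{\rho\le\rho(x)+\varepsilon\}. \tag{2.2}$$

**Lemma 2.1.** *A continuous psh function $\phi$ on a corona satisfies $\phi\le\max_{\{\rho=c\}}\phi$ on $\{\rho\le c\}$.*

*Proof.* Among the maximum points of $\phi$ on $\{c'\le\rho\le c\}$, choose $x$ with $\rho(x)$ largest. Suppose $\rho(x)<c$. A small nonconstant holomorphic disc through $x$ in $\{P_x=0\}$ stays in $\{c'\le\rho\le c\}$. So $\phi$ is constant on the disc, which contradicts the choice of $x$. ∎

**Lemma 2.2.** *Let $u$ be a $\bar\partial$-closed $(0,1)$-current on a corona $X$, with values in a holomorphic vector bundle. Every solution of $\bar\partial v=u$ on $\{\rho>c\}$, $c<b$, extends uniquely to a solution on $X$. In particular, holomorphic functions extend from $\{\rho>c\}$ to $X$.*

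*Proof.* Since $\rho$ is proper and has no local maximum, each component of each set $\{\rho>c'\}$ meets $\{\rho>c\}$. This gives uniqueness on all these sets. Hence there is a smallest $c_1\ge a$ such that $v$ extends to $\{\rho>c_1\}$. Suppose $c_1>a$.

We use the local extension theorem of Andreotti and Grauert [AG], which allows critical points. It says that if $\rho(x)=c_1$ and $U$ is a neighbourhood of $x$, then a holomorphic function on $U\cap\{\rho>c_1\}$ agrees near $x$ with a unique holomorphic germ at $x$.

Near such a point $x$ we have $u=\bar\partial v_0$, and $v-v_0$ is holomorphic. So $v$ extends to a section of the sheaf of solutions over the closed set $\{\rho\ge c_1\}$, and hence over a neighbourhood of that set. By properness, the neighbourhood contains some $\{\rho>c_2\}$ with $c_2<c_1$. This is a contradiction. ∎

**Proposition 2.3** (cf. [AS, EH]). *If some band of $X$ has an injective holomorphic immersion into $\mathbb C^N$, then $X$ has a normal Stein filling.*

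*Proof.* Apply the Harvey–Lawson theorem [HL] to a regular level set and normalize. This gives a band $B=\{s<\rho<t\}$, $s>a$, with a filling $V=B\cup K$ that is a normal Stein surface. Embed $V$ as a closed subvariety of an affine space. By Lemma 2.2 and the identity theorem, the inclusion $B\to V$ extends to a holomorphic map
$$\Phi:X'=\{\rho<t\}\to V.$$
We show that $\Phi$ is an open embedding.

The function $\hat\rho$ equal to $\rho$ on $B$ and to $s$ on $K$ is continuous and psh on $V$. Lemma 2.1, applied to $\hat\rho\circ\Phi$, gives $\Phi(\{\rho\le s\})\subset K$. Thus the fibres over $B$ are single points, and the other fibres lie in $\{\rho\le s\}$. So $\rho$ attains a maximum on each irreducible component of each fibre, and the fibres are discrete. Since $V$ is a normal surface, $\Phi$ is open.

Let $Z=\{(x,y):\Phi(x)=\Phi(y)\}$. Its projections to $X'$ are open, so all its irreducible components have dimension at least two. Let $Z'$ be the union of the components not contained in the diagonal. Then $Z'\subset\{\rho\le s\}^2$.

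Suppose $Z'\ne\emptyset$. By properness, $\min(\rho(x),\rho(y))$ attains its maximum $m$ on $Z'$, say at $(x_0,y_0)$ with $m=\rho(x_0)\le\rho(y_0)$. The set $Z'\cap\{P_{y_0}(y)=0\}$ contains a nonconstant holomorphic disc $(x(\zeta),y(\zeta))$ centred at $(x_0,y_0)$. Neither component of the disc is constant, because the fibres are discrete. For small $\zeta\neq0$, (2.1) gives $\rho(y(\zeta))>m$, and therefore $\rho(x(\zeta))\le m=\rho(x(0))$. This contradicts strict plurisubharmonicity.

So $\Phi$ is injective, and by normality it is an open embedding. Gluing $V$ and $X$ along $\Phi$ gives a normal filling of $X$. It has a psh exhaustion that is strictly psh outside $K$. Any compact curve in it would lie in $K\subset V$, so there is none. Hence the filling is Stein. ∎

## 3. The maximal analytic continuation

**Definition.** A Kähler manifold $(S,\omega)$ is *approximately complete* if there are complete Hermitian metrics $g_k$ and smooth functions $\theta_k:S\to[0,1]$ such that:

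- $g_k\to\omega$ in $C^\infty_{\rm loc}$;
- $g_k$ is Kähler near $\operatorname{supp}\theta_k$;
- $|d\theta_k|_{g_k}\le C/k$, and on each compact set $\theta_k=1$ for large $k$.

Completeness refers to each component. The supports of the $\theta_k$ need not be compact, so the property passes to covering spaces.

**Proposition 3.1.** *If a complex surface $B$ has a simple holomorphic immersion into a complete Kähler manifold $(Y,\omega_Y)$, then $B$ is an open subset of an approximately complete Kähler surface.*

The proof occupies the rest of this section.

Let $\mathfrak S$ be the set of all germs of two-dimensional complex submanifolds of $Y$. Each locally closed two-dimensional submanifold of $Y$ maps injectively to $\mathfrak S$ by taking germs, and we use these maps as charts. By the identity theorem $\mathfrak S$ is Hausdorff. The base point map $j:\mathfrak S\to Y$ is a holomorphic immersion.

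A simple immersion of $B$ lifts to an open embedding $B\subset\mathfrak S$. Let $S$ be the union of the components of $\mathfrak S$ that meet $B$, and put $\omega=j^*\omega_Y$. Each component is Riemannian, hence second countable.

Let $p:G\to Y$ be the Grassmann bundle of complex 2-planes in $TY$. Let $\gamma:S\to G$ send a germ to its tangent plane. Then $p\circ\gamma=j$.

Take coordinates $(z,w)\in\mathbb C^2\times\mathbb C^{n-2}$ on $Y$ whose range contains $\{|z|\le1,|w|\le1\}$. The planes $dw=\xi\,dz$ at points $(z,w)$, with $|z|,|w|,|\xi|<1$, form an open set $\Omega\subset G$. We call it a *standard chart*. Standard charts cover $G$.

The set $S_\Omega=\gamma^{-1}(\Omega)$ is an unramified Riemann domain over $\mathbb C^2$ via $z$. On it the metrics $|dz|^2$ and $\omega$ are uniformly equivalent. Let $\delta_\Omega(x)\in(0,1]$ be its boundary distance, that is, the radius of the largest ball about $z(x)$ that lifts to $S_\Omega$ through $x$.

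**Lemma 3.2.**

(a) *The function $-\log\delta_\Omega$ is continuous and psh.*

(b) *If $\Omega,\Omega'$ are standard charts and $L\subset\Omega\cap\Omega'$ is compact, then $\log\delta_\Omega-\log\delta_{\Omega'}$ is bounded on $\gamma^{-1}(L)$.*

*Proof.* (a) Consider the étalé space of germs of holomorphic maps $h$ from $\mathbb C^2$ to $\mathbb C^{n-2}$. Each of its components is the domain of existence of a holomorphic map, hence is Stein by the theorems of Cartan–Thullen and Oka. The maps $z$, $h$ and $h'$ are holomorphic on this space.

A point of $S_\Omega$ is the germ of a graph $w=h(z)$. This identifies $S_\Omega$ with a union of components of the open subset $\{|z|,|h|,|h'|<1\}$ of the étalé space. So the components of $S_\Omega$ are Stein, and (a) is the standard property of the boundary distance of a Stein Riemann domain [Hö, §5.4].

(b) Let $x\in\gamma^{-1}(L)$ and $\delta=\delta_\Omega(x)$. Let $\sigma$ be the lift through $x$ of the ball of radius $\delta$ about $z(x)$. The holomorphic map $\gamma\circ\sigma$ takes values in $\Omega$, which has coordinate diameter less than $4$. The Schwarz lemma gives
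$$|\gamma(\sigma(z))-\gamma(x)|\le4|z-z(x)|/\delta .$$
So there is $\eta\in(0,1)$, independent of $x$, such that the compact set $\Sigma=\sigma(\{|z-z(x)|\le\eta\delta\})$ lies in $S_\Omega\cap S_{\Omega'}$.

On this intersection $|dz'|\ge c|dz|$ for a constant $c>0$, where $z'$ is the projection of $S_{\Omega'}$. A path from $x$ of $|dz'|$-length less than $c\eta\delta$ therefore stays in $\Sigma$. Hence all segments of such length starting at $z'(x)$ lift to $S_{\Omega'}$, and $\delta_{\Omega'}(x)\ge c\eta\delta$. Now exchange the two charts. ∎

**Lemma 3.3.** *Let $Y'\Subset Y$ be open and $S'=S\cap j^{-1}(Y')$. There is a Kähler metric $\omega'$ on $S'$ with the following property: a path $\alpha:[0,1)\to S'$ of finite $\omega'$-length converges in $S'$ whenever $j\circ\alpha$ converges in $Y'$.*

*Proof.* Choose finitely many standard charts $\Omega_i$ and functions $\eta_i\in C_c^\infty(\Omega_i,[0,1])$ such that the interiors of the sets $\{\eta_i=1\}$ cover $p^{-1}(\overline{Y'})$. Write $L_i=\operatorname{supp}\eta_i$ and $\delta_i=\delta_{\Omega_i}$.

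There is a Kähler form $\omega_G$ near the compact set $\bigcup\overline{\Omega_i}$. Indeed, the dual of the determinant of the tautological bundle has curvature positive along the fibres of $p$, and we add a large multiple of $p^*\omega_Y$.

Apply Richberg's approximation theorem [De, I.5] to $-\log\delta_i+|z|^2$. We get smooth psh functions $\psi_i$ on $S_{\Omega_i}$ with $|\psi_i+\log\delta_i|\le2$. By Lemma 3.2(b) there is a constant $A$ with $|\psi_i-\psi_l|<A-3$ on $\gamma^{-1}(L_i\cap L_l)$ for all $i,l$. For $x\in S'$ put
$$\psi(x)=3+\operatorname{max}_{\rm reg}\{\psi_i(x)+A\eta_i(\gamma(x)):\ \gamma(x)\in L_i\}.$$
Here $\max_{\rm reg}$ is the regularized maximum [De, I.5]. It is smooth, convex and nondecreasing, it dominates the maximum, and it commutes with adding a constant. It ignores any entry that is at least $2$ below the largest.

If $\gamma(x)\in\partial L_i$, then $\eta_i(\gamma(x))=0$, so the $i$-th entry is ignored near $x$. Hence $\psi$ is smooth. For some constant $C$ it satisfies
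$$\psi\ge1,\qquad i\partial\bar\partial\psi\ge-C\gamma^*\omega_G,\qquad \psi\ge-\log\delta_i\ \text{ on }S'\cap\gamma^{-1}(L_i).$$
Define
$$\omega'=(C+1)\gamma^*\omega_G+i\partial\bar\partial(\psi-\log\psi)\ \ge\ \gamma^*\omega_G+i\partial\log\psi\wedge\bar\partial\log\psi .$$

Let $\alpha$ be as in the statement. By this inequality, $\psi$ is bounded along $\alpha$, and $\gamma\circ\alpha$ converges to an interior point of some $L_i$. Thus $\delta_i\ge c>0$ on a tail of $\alpha$. A shorter tail has $|dz|$-length less than $c/2$, so it stays in a compact lifted ball. Hence $\alpha$ converges. ∎

*Proof of Proposition 3.1.* Since $Y$ is complete, it has a smooth proper function $\beta\ge0$ with $|d\beta|\le1$. Fix a smooth $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\theta_k=\zeta(\beta\circ j/k),\qquad \kappa_k=\theta_{3k}.$$
Let $\omega_k'$ be given by Lemma 3.3 for $Y'=\{\beta<7k\}$, and let $g_0$ be any complete Hermitian metric on $S$. Set
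$$g_k=\omega+\epsilon_k\kappa_k\omega_k'+(1-\kappa_k)g_0,$$
with $\epsilon_k>0$ so small that $g_k\to\omega$ in $C^\infty_{\rm loc}$. Then $g_k$ is Kähler on $\{\beta\circ j<3k\}$, which contains $\operatorname{supp}\theta_k$. Also $|d\theta_k|_{g_k}\le C/k$, because $g_k\ge\omega$.

It remains to check completeness. If $\alpha$ has finite $g_k$-length, then $j\circ\alpha$ converges in $Y$, so $\kappa_k$ has a limit along $\alpha$. If the limit is positive, $\alpha$ converges by Lemma 3.3. Otherwise it converges because $g_0$ is complete. ∎

## 4. Holomorphic functions: proof of (4)⇒(1)

By Propositions 3.1 and 2.3, it suffices to prove the following.

**Proposition 4.1.** *Let a corona $B$ be an open subset of an approximately complete Kähler surface $(S,\omega)$. Then some band of $B$ has an injective holomorphic immersion into some $\mathbb C^N$.*

### Step 1. Making the band separate

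After shrinking $B$ and changing $\rho$ by an increasing affine map, assume $\rho(B)=(-2,8)$. Choose a smooth nondecreasing $\vartheta:[-2,8]\to[-2,8]$ that equals $-2$ near $-2$, equals $8$ near $8$, and is the identity on $[-1,7]$.

Since $\rho$ is proper, $\vartheta\circ\rho$ modulo $10$ extends by a constant to a smooth map $S\to\mathbb R/10\mathbb Z$. Replace $S$ by the pull-back of the covering $\mathbb R\to\mathbb R/10\mathbb Z$. The new surface is still approximately complete. It carries a smooth function $r:S\to\mathbb R$ such that $\{-1<r<7\}$ is identified with the band $\{-1<\rho<7\}$, with $r=\rho$ there.

In particular, $\{0\le r\le6\}$ is compact and $r$ is strictly psh near it. Put $W=\{r<6\}$.

### Step 2. Metrics and weights

We consider only $k$ so large that $\theta_k=1$ and $\omega/2\le g_k\le2\omega$ near $\{0\le r\le6\}$. All constants below are independent of $k$. Choose smooth functions of one variable as follows:

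- $\tau$ is convex, $\tau=0$ on $(-\infty,0]$, and $\tau'>0$ on $(0,\infty)$;
- $\mu$ is convex on $(-\infty,6)$, $\mu=0$ on $(-\infty,4]$, and $\mu''(t)=(6-t)^{-2}$ on $[5,6)$;
- $\lambda=0$ on $(-\infty,3]$ and $\lambda=1$ on $[4,\infty)$.

The metric $\tilde g_k=g_k+i\partial\bar\partial\mu(r)$ is complete on $W$ and Kähler near $W\cap\operatorname{supp}\theta_k$. Fix $A$ with $A\,i\partial\bar\partial r+\operatorname{Ric}\omega\ge2\omega$ on $\{4\le r\le6\}$, and put
$$\varphi_k=-(1-\lambda(r))\,\tau(r)+\lambda(r)\Big(Ar+\mu(r)+\log\frac{dV_{\tilde g_k}}{dV_\omega}\Big).$$
Both $\tilde g_k$ and $\varphi_k$ converge in $C^\infty_{\rm loc}(W)$. For some $c>0$,

$$-i\partial\bar\partial\varphi_k\ge0\ \text{ on }\{r<3\},\qquad -i\partial\bar\partial\varphi_k\ge c\,\tilde g_k\ \text{ on }\{1\le r\le2\}. \tag{4.1}$$

On $\{4<r<6\}$ we have

$$i\partial\bar\partial\varphi_k+\operatorname{Ric}\tilde g_k=A\,i\partial\bar\partial r+\operatorname{Ric}\omega+i\partial\bar\partial\mu(r)\ge\tilde g_k. \tag{4.2}$$

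Let $\|\cdot\|_k$ be the $L^2$ norm on $W$ for the metric $\tilde g_k$ and the weight $e^{-\varphi_k}$. Let $\|\cdot\|_{k,I}$ be the same norm taken over $\{r\in I\}$. With $\bar\partial_k^*$ the corresponding adjoint, put
$$Q_k(u)=\|\bar\partial u\|_k^2+\|\bar\partial_k^*u\|_k^2.$$

### Step 3. The estimate

Let $L=\{2\le r\le5\}$. We claim that there are a constant $C$ and a bounded linear map $\ell:L^2_{0,1}(L,\omega)\to\mathbb C^m$, both independent of $k$, such that

$$\|u\|_{k,[1,6)}^2\le C\,q_k(u),\qquad q_k(u):=Q_k(u)+k^{-2}\|u\|_k^2+|\ell(u|_L)|^2, \tag{4.3}$$

for all $(0,1)$-forms $u$ in $H_k=\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\bar\partial_k^*$. Since $\tilde g_k$ is complete, test forms are dense in $H_k$ for the graph norm [De, VIII.3]. So we may assume that $u$ is a test form.

We use the Bochner–Kodaira–Nakano inequality [De, VII]. Consider a test form $v$ on a Kähler surface, with values in a Hermitian line bundle whose curvature eigenvalues are $\gamma_1,\gamma_2$. Then $\|\bar\partial v\|^2+\|\bar\partial^*v\|^2$ is at least
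$$\int\min(\gamma_1,\gamma_2)|v|^2\ \text{ in bidegree }(2,1),\qquad \int\min(-\gamma_1,-\gamma_2)|v|^2\ \text{ in bidegree }(0,1).$$

Let $v$ be a test $(0,1)$-form. The second inequality and (4.1) give
$$c\|v\|_{k,[1,2]}^2\le Q_k(v)\qquad\text{if }\operatorname{supp}v\subset\{r<3\}\cap\operatorname{supp}\theta_k .$$
We may also view $v$ as a $(2,1)$-form with values in the anticanonical bundle. Then the first inequality and (4.2) give
$$\|v\|_k^2\le Q_k(v)\qquad\text{if }\operatorname{supp}v\subset\{4<r<6\}.$$

Take cutoffs $\chi_1,\chi_2$ with $\chi_1=1$ on $(-\infty,2]$, $\operatorname{supp}\chi_1\subset(-\infty,3)$, $\chi_2=1$ on $[5,\infty)$ and $\operatorname{supp}\chi_2\subset(4,\infty)$. Apply the last two estimates to $\chi_1(r)\theta_ku$ and $\chi_2(r)u$ respectively. For any cutoff $\chi$ we have $Q_k(\chi u)\le2Q_k(u)+C\||d\chi|\,u\|_k^2$. Therefore

$$\|u\|_{k,[1,6)}^2\le C\big(Q_k(u)+k^{-2}\|u\|_k^2+\|u\|_{L^2(L,\omega)}^2\big). \tag{4.4}$$

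Now fix $\chi\in C_c^\infty(\{1<r<6\})$ equal to $1$ on $L$. The metrics and weights converge smoothly near $\operatorname{supp}\chi$. So Gårding's inequality holds uniformly in $k$, for a fixed Sobolev norm:
$$\|\chi u\|_{W^{1,2}}^2\le C\big(Q_k(u)+\|u\|_{k,[1,6)}^2\big).$$
Let $\ell$ consist of the first $m$ coefficients in an orthonormal basis of $L^2_{0,1}(L,\omega)$. Given $\eta>0$, Rellich's theorem shows that for large $m$,
$$\|u\|_{L^2(L,\omega)}^2\le\eta\|\chi u\|_{W^{1,2}}^2+|\ell(u|_L)|^2 .$$
Insert these two inequalities into (4.4). For small $\eta$, the term $\|u\|^2_{k,[1,6)}$ on the right can be absorbed. This proves (4.3).

### Step 4. Solving $\bar\partial$

Let $\mathcal F$ be the Hilbert space of $\bar\partial$-closed $(0,1)$-forms in $L^2(W,\omega)$ that vanish on $\{r<1\}$, with norm $\|\cdot\|$. On $\{4\le r<6\}$ we have $\tilde g_k\ge\omega/2$ and
$$e^{-\varphi_k}dV_{\tilde g_k}=e^{-Ar-\mu(r)}dV_\omega\le C\,dV_\omega .$$
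Hence $\|f\|_k\le C\|f\|$ for $f\in\mathcal F$.

**Claim.** *There are constants $C_J$, indexed by the compact sets $J\subset W$, such that every $f\in\mathcal F\cap\bar\partial L^2_{\rm loc}(W)$ has a solution of $\bar\partial v=f$ with*

$$\|v\|_{L^2(J,\omega)}\le C_J\|f\|\quad\text{for all }J. \tag{4.5}$$

*Proof.* The form $q_k$ makes $H_k$ a Hilbert space. For $f\in\mathcal F$, (4.3) gives $|\langle f,\phi\rangle_k|\le C\|f\|\,q_k(\phi)^{1/2}$. By the Riesz theorem there is $u_k\in H_k$, depending linearly on $f$, with
$$q_k(u_k,\phi)=\langle f,\phi\rangle_k\ \text{ for all }\phi\in H_k,\qquad q_k(u_k)^{1/2}\le C\|f\|.$$
Put $v_k=\bar\partial_k^*u_k$ and $T_kf=\ell(u_k|_L)$. Then $\|v_k\|_k\le C\|f\|$, and the linear maps $T_k:\mathcal F\to\mathbb C^m$ are uniformly bounded.

Let $\ell_k^*$ be the adjoint of $\phi\mapsto\ell(\phi|_L)$ with respect to $\|\cdot\|_k$. These adjoints are uniformly bounded. With $e_k=k^{-2}u_k+\ell_k^*T_kf$, we have

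$$\langle f,\phi\rangle_k=\langle v_k,\bar\partial_k^*\phi\rangle_k+\langle\bar\partial u_k,\bar\partial\phi\rangle_k+\langle e_k,\phi\rangle_k \tag{4.6}$$

and
$$\|e_k\|_k\le C\big(k^{-1}\|f\|+|T_kf|\big).$$

Let $\Pi_k$ be the orthogonal projection onto $\ker\bar\partial$. For a test form $\phi$ we have $\phi-\Pi_k\phi\in(\ker\bar\partial)^\perp\subset\ker\bar\partial_k^*$. So $\Pi_k\phi\in H_k$ and $\bar\partial_k^*\Pi_k\phi=\bar\partial_k^*\phi$. Applying (4.6) to $\Pi_k\phi$, and using $\Pi_kf=f$, we get
$$f=\bar\partial v_k+\Pi_ke_k$$
in the sense of distributions.

By weak compactness, pass to a subsequence along which $T_k$ converges pointwise to a bounded linear map $T:\mathcal F\to\mathbb C^m$. If $Tf=0$, then $\|\Pi_ke_k\|_k\to0$. A weak $L^2_{\rm loc}$ limit point $v$ of $(v_k)$ then satisfies $\bar\partial v=f$ and (4.5).

Finally, choose exact forms $f_i=\bar\partial w_i\in\mathcal F$, $1\le i\le m'$, such that the $Tf_i$ form a basis of $T(\mathcal F\cap\bar\partial L^2_{\rm loc})$. Every exact $f\in\mathcal F$ can be written as $f_0+\sum c_if_i$ with $Tf_0=0$ and $\|f_0\|+\sum|c_i|\le C\|f\|$. Adding $\sum c_iw_i$ to the solution for $f_0$ proves the claim. ∎

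### Step 5. Embedding a band

Apply (2.1) and (2.2) to $r$ and the compact set $\{5\le r\le6\}$, using balls contained in $\{1<r<7\}$ and $\varepsilon<1$. Let $6-\varepsilon<r(x)<6$ and $q\in\{1,z_1,z_2\}$. The forms
$$f_\nu=\bar\partial(\chi_xe^{\nu P_x}q)\big|_W$$
are exact elements of $\mathcal F$. By (2.2) they tend to $0$ both in $\mathcal F$ and in $C^\infty_{\rm loc}(W)$. The claim and interior elliptic regularity give solutions $v_\nu$ of $\bar\partial v_\nu=f_\nu$ that tend to $0$ in $C^\infty_{\rm loc}(W)$. The functions
$$h_\nu=\chi_xe^{\nu P_x}q-v_\nu$$
are holomorphic on $W$.

For $q=z_i$ we get $dh_\nu(x)\to dz_i$. For $q=1$ we get $h_\nu(x)\to1$, while (2.1) gives $h_\nu(y)\to0$ whenever $y\ne x$ and $r(y)\le r(x)$.

So $\mathcal O(W)$ separates points and gives local coordinates on $\{6-\varepsilon<r<6\}$. By compactness, finitely many of these functions give an injective immersion of any relatively compact band in this set. This proves Proposition 4.1, and with it (4)⇒(1) and the last assertion of Theorem A. ∎

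## 5. Meromorphic functions: proof of (3)⇒(4)

Let $\mathcal M$ be the ring of meromorphic functions on $B$, and suppose that it separates the points of a dense open set $U$. We construct a simple immersion of a smaller band into a product of projective lines.

**Step 1.** *There are $f,g\in\mathcal M$ such that $df\wedge dg\not\equiv0$ on each component of $B$.*

Work on one component. Take a nonconstant $f$ and a point of $U$ where $f$ is holomorphic with $df\ne0$. If $df\wedge dg\equiv0$ for all $g$, then no element of $\mathcal M$ separates points on the local level curve of $f$ through this point. This contradicts the hypothesis.

**Step 2.** *For every irreducible curve $C\subset B$, some pair in $\mathcal M$ gives holomorphic coordinates at all points of $C$ outside a discrete set.*

Work on the component of $B$ containing $C$, and put $R=\{h\in\mathcal M:\operatorname{ord}_Ch\ge0\}$. For every $h\neq0$, either $h$ or $1/h$ lies in $R$.

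First, some $u\in R$ is nonconstant on $C$. To see this, choose $f,g\in R$ with $df\wedge dg\not\equiv0$ and with $\operatorname{ord}_C(df\wedge dg)\ge0$ minimal. If both are constant on $C$, we may subtract constants and assume $0<\operatorname{ord}_Cf\le\operatorname{ord}_Cg$. Then $g/f\in R$, and $df\wedge d(g/f)=f^{-1}df\wedge dg$ has smaller order, a contradiction.

Fix such a $u$. Choose $v\in R$ with $du\wedge dv\not\equiv0$ of minimal order along $C$, and call this order $m-1$. By minimality, the derivation
$$Dh=\frac{du\wedge dh}{du\wedge dv}$$
maps $R$ to $R$. Around a general point of $C$ there is a coordinate bidisc $\Delta$ on which
$$C=\{w=0\},\qquad u=z,\qquad v=v_0(z)+w^m,\qquad D=\frac1{mw^{m-1}}\frac{\partial}{\partial w}.$$

Let $h\in R$, and expand $h=\sum h_l(z)w^l$ near a general point of $C\cap\Delta$. Then
$$D^kh=\sum_l\ \prod_{i=0}^{k-1}\Big(\frac lm-i\Big)\,h_l(z)\,w^{l-km}.$$
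Since $D^kh\in R$ for all $k$, we have $h_l=0$ unless $m$ divides $l$. By the identity theorem, every element of $R$, and hence of $\mathcal M$, is invariant on $\Delta$ under $w\mapsto e^{2\pi i/m}w$. As $\mathcal M$ separates the points of a dense open set, $m=1$. So $u,v$ are coordinates outside a proper analytic subset of $C$.

**Step 3.** Fix a band $B_1\Subset B$. The pair from Step 1 gives coordinates outside a curve, and only finitely many irreducible components of this curve meet $B_1$. Add a pair from Step 2 for each of them. The resulting meromorphic map $F$ to some $(\mathbb P^1)^N$ is a holomorphic immersion on $B_1$ outside a finite set. Choose bands $B_3\Subset B_2\subset B_1$ that avoid this set.

The analytic set $Z=\{(x,y)\in B_2\times B_2:F(x)=F(y)\}$ has discrete fibres over both factors, so $\dim Z\le2$. Let $Z_1,\dots,Z_p$ be its two-dimensional irreducible components that meet $B_3\times B_3$ and are not contained in the diagonal.

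At a general point of $Z_i$ both projections are locally biholomorphic. Hence $Z_i$ contains a point $(x_i,y_i)\in U\times U$ with $x_i\ne y_i$. Choose $h_i\in\mathcal M$ separating $x_i$ and $y_i$.

On a band $B_4\subset B_3$ that contains no indeterminacy point of any $h_i$, the map $F'=(F,h_1,\dots,h_p)$ is a holomorphic immersion into $(\mathbb P^1)^{N+p}$. Suppose it is not simple. Then there is a biholomorphism $\sigma$ between disjoint nonempty open subsets of $B_4$ with $F'\circ\sigma=F'$. Its graph contains a nonempty open subset of some $Z_i$. So the meromorphic function $h_i(x)-h_i(y)$ vanishes identically on $Z_i$, contrary to the choice of $h_i$. ∎

## 6. Hausdorff cohomology: proof of (2)⇒(3)

The hypothesis means that $\bar\partial:C^\infty(B,E)\to C^\infty_{0,1}(B,E)$ has closed range. We first show that for $x\ne y$ the evaluation map $H^0(B,E)\to E_x\oplus E_y$ is onto.

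Otherwise some nonzero functional
$$T(\sigma)=\alpha(\sigma(x))+\beta(\sigma(y)),\qquad \alpha\in E_x^*,\ \beta\in E_y^*,$$
vanishes on $H^0(B,E)$. After exchanging $x$ and $y$ if necessary, we have $\alpha\ne0$ and $\operatorname{supp}T\subset\{\rho\le c\}$, where $c=\rho(x)$.

By the open mapping and Hahn–Banach theorems, there is a continuous functional $u$ on $C^\infty_{0,1}(B,E)$ with $T(\sigma)=u(\bar\partial\sigma)$ for all smooth $\sigma$. Thus $u$ is a compactly supported $(0,1)$-current with values in $\Lambda^2T^*B\otimes E^*$, and it is $\bar\partial$-closed on the corona $\{\rho>c\}$.

For $c'$ close to $\sup_B\rho$, the zero section solves $\bar\partial v=u$ on $\{\rho>c'\}$. By Lemma 2.2 it extends to a solution $v$ on $\{\rho>c\}$.

Choose a ball about $x$ as in (2.1) that misses $y$ and on which $E$ is trivial. Let $\varepsilon$ be as in (2.2). Take a smooth function $\chi$ equal to $0$ near $\{\rho\le c\}$ and to $1$ on $\{\rho\ge c+\varepsilon/2\}$. Then $\chi v$ has compact support. The current $u'=u-\bar\partial(\chi v)$ has compact support in $\{\rho\le c+\varepsilon/2\}$ and still satisfies $T(\sigma)=u'(\bar\partial\sigma)$.

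Let $q$ be a holomorphic section on the ball with $\alpha(q(x))=1$. By (2.2),
$$1=T(\chi_xe^{\nu P_x}q)=u'\big(\bar\partial(\chi_xe^{\nu P_x}q)\big)\longrightarrow0 .$$
This contradiction proves surjectivity.

Let $e$ be the rank of $E$. Choose global holomorphic sections $s_1,\dots,s_e$ that form a basis at both $x$ and $y$, and a section $s$ with $s(x)=0$ and $s(y)=s_1(y)$. The quotient
$$\frac{s\wedge s_2\wedge\dots\wedge s_e}{s_1\wedge s_2\wedge\dots\wedge s_e}$$
is meromorphic on the components of $B$ that contain $x$ or $y$. Extend it by zero to the other components. It is holomorphic at $x$ and $y$, with values $0$ and $1$. This proves (3) and completes the proof of Theorem A. ∎

## 7. Proofs of the corollaries

Suppose that a compact CR 3-manifold $M$ is the strictly pseudoconvex boundary of a smooth complex collar, and that the interior of the collar has an injective holomorphic immersion into a complete Kähler manifold. We show that $M$ is embeddable.

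Let $r\le0$ be a defining function of $M$. For large $A$, the function $\rho=e^{Ar}-1$ is strictly psh near $M$. So $X=\{-\epsilon<\rho<0\}$ is a corona for small $\epsilon$. By Theorem A it has a normal Stein filling. After resolving the finitely many singular points, $M$ is the strictly pseudoconvex boundary of a compact complex manifold. Such a boundary is embeddable [Ko]; see also [MY, §§1, 3].

*Proof of Corollary B.* Near $x\in M$, project in local holomorphic coordinates onto the complex 2-plane $T_xM+JT_xM$. This exhibits $M$ as the graph of a smooth CR map over a strictly pseudoconvex hypersurface in $\mathbb C^2$. By Lewy's theorem the map extends holomorphically to the pseudoconvex side, smoothly up to the boundary. By boundary uniqueness, the graphs of these extensions agree near $M$ and form a complex collar of $M$ in $Y$ (cf. [HL]). Hence $M$ is embeddable.

If $Y$ is compact, it is disc-convex. Sarkis's theorem, stated in §1, then shows that $M$ bounds a holomorphic chain in $Y$. ∎

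*Proof of Corollary C.* A compact component of $(\partial\mathbb B^2\setminus\Lambda)/\Gamma$ is a strictly pseudoconvex boundary component of $(\overline{\mathbb B^2}\setminus\Lambda)/\Gamma$. The interior of a collar of it is an open subset of $\mathbb B^2/\Gamma$, which is complete Kähler for the Bergman metric. ∎

## References

[AG] A. Andreotti, H. Grauert, *Théorèmes de finitude pour la cohomologie des espaces complexes*, Bull. Soc. Math. France 90 (1962), 193–259.

[AS] A. Andreotti, Y.-T. Siu, *Projective embedding of pseudoconcave spaces*, Ann. Scuola Norm. Sup. Pisa 24 (1970), 231–278.

[BL] M. Brumberg, J. Leiterer, *On the compactification of concave ends*, Math. Ann. 347 (2010); arXiv:0808.4148.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.

[DH] P. Dolbeault, G. Henkin, *Chaînes holomorphes de bord donné dans $\mathbb{CP}^n$*, Bull. Soc. Math. France 125 (1997), 383–445.

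[EH] C. Epstein, G. Henkin, *Can a good manifold come to a bad end?*, Proc. Steklov Inst. Math. 235 (2001).

[El] G. Elencwajg, *Pseudo-convexité locale dans les variétés kählériennes*, Ann. Inst. Fourier 25 (1975), 295–314.

[HL] F. R. Harvey, H. B. Lawson, *On boundaries of complex analytic varieties, I*, Ann. of Math. 102 (1975), 223–290.

[Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[Ko] J. J. Kohn, *The range of the tangential Cauchy–Riemann operator*, Duke Math. J. 53 (1986), 525–545.

[MD] G. Marinescu, T.-C. Dinh, *On the compactification of hyperconcave ends and the theorems of Siu–Yau and Nadel*, Invent. Math. 164 (2006), 233–248; arXiv:math/0210485.

[MY] G. Marinescu, N. Yeganefar, *Embeddability of some strongly pseudoconvex CR manifolds*, Trans. Amer. Math. Soc. 359 (2007); arXiv:math/0403044.

[Ro] H. Rossi, *Attaching analytic spaces to an analytic space along a pseudoconcave boundary*, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 242–256.

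[Sa] F. Sarkis, *Problème de Plateau complexe dans les variétés kählériennes*, Bull. Soc. Math. France 130 (2002); arXiv:math/9905060.
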